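\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\E{\mathbf E}\def\P{\mathbf P}\def\bI{\mathbf 1}
\def\cK{\mathcal K}\def\cQ{\mathcal Q}\def\cE{\mathcal E}\def\cH{\mathcal H}
\def\cM{\mathcal M}\def\cT{\mathcal T}\def\cY{\mathcal Y}
\def\bn{\mathbf n}\def\bw{\mathbf w}\def\eps{\epsilon}\def\Id{\mathrm{Id}}
\def\sZ{\mathsf Z}\def\sE{\mathsf E}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Stable L\'evy motion and Brownian motion\\ for billiards with cusps in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study dispersing billiards with finite horizon in dimension $d\ge3$ whose scatterers touch. Let $\beta$ be the order of the flattest contact. For $\beta>d$, we prove that normalized Birkhoff sums of H\"older observables converge to an $\alpha$-stable L\'evy motion with $\alpha=1+\frac{d-1}{\beta-1}$. They converge to Brownian motion with normalization $\sqrt{n\log n}$ for $\beta=d$, and with normalization $\sqrt n$ for $\beta<d$. The last case includes packings of touching balls. The L\'evy measure is given by a problem of classical potential scattering, and a single cusp can produce jumps of both signs. Such theorems were previously known only in the plane. We make no hypothesis of ergodicity, algebraicity or complexity.
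\end{abstract}

\tableofcontents

\section{Introduction}

Dispersing billiards are among the few mechanical systems for which the fluctuations predicted by statistical physics can be derived from the equations of motion. When the scatterers are disjoint, the fluctuations are expected to be Gaussian. When two scatterers touch, the particle can make a very long series of collisions in the cusp between them, and these series may dominate the Birkhoff sums.

In the plane this mechanism is well understood. For Machta's table \cite{Mac83}, bounded by tangent circles, correlations decay polynomially \cite{CM07} and the central limit theorem requires the normalization $\sqrt{n\log n}$ \cite{BCD11}. Cusps of flatness $\beta>2$ were introduced in \cite{Zha17}, and lead to stable laws of index $\beta/(\beta-1)$ \cite{JZ18}. Jung, P\`ene and Zhang \cite{JPZ20} proved convergence to a L\'evy motion for tables with several asymmetric cusps. The topology of this convergence is studied in \cite{MV20,JMPVZ21}, and planar infinite cusps in \cite{LPZ26}. These results rest on the planar theory of hyperbolic maps with singularities.

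Much less is available for $d\ge3$, even for disjoint scatterers (see \cite{Sza17}). Ergodicity was proved for algebraic scatterers \cite{BCST02}, or under a hypothesis on the complexity of the singularities \cite{BBT08}. Exponential mixing was proved under a complexity hypothesis \cite{BT08} which has not been verified for any table. Very recently, Canestrari, Chen and Liverani \cite{CCL26} removed that hypothesis for disjoint balls in dimension three. We know of no limit theorem for cusps when $d\ge3$. Here we obtain the limit laws in every dimension and for every flatness. The threshold between Brownian and L\'evy behaviour turns out to be $\beta=d$.

We now describe the tables. Let $d\ge3$ and $m:=d-1$. The \emph{scatterers} form a lattice-periodic, locally finite family of compact convex bodies in $\R^d$, with $C^1$ boundaries and disjoint interiors. The table $Q$ is the complement of their interiors modulo the lattice. A \emph{cusp} is a point common to two scatterers, and we suppose that there is at least one. Away from the cusps, the boundaries are $C^3$ and their second fundamental form $\mathrm{II}$ is positive definite. Near a cusp $P$, in Euclidean coordinates $(y,z)\in\R^m\times\R$ centred at $P$, the two scatterers are $\{z\ge h_+(y)\}$ and $\{z\le-h_-(y)\}$, where
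\begin{equation}\label{cusp}
D^j(h_\pm-H_\pm)(y)=o(|y|^{\beta-j}),\qquad 0\le j\le3 .
\end{equation}
Here $H_\pm$ are positively homogeneous of degree $\beta=\beta_P\ge2$, and are $C^3$ with positive definite Hessian off the origin. We call $y$ horizontal and $z$ vertical, and put $h:=h_++h_-$ and $H:=H_++H_-$. Touching balls have $\beta=2$. We set
\[
\beta_*:=\max_P\beta_P,\qquad \alpha:=1+\frac{d-1}{\beta_*-1}.
\]
We assume \emph{finite horizon}: every line meets the interior of a scatterer. Periodic families of disjoint balls with finite horizon exist in every dimension \cite{HZ00} (see also \cite{NT26}). Inserting a small touching pair gives examples of any flatness. Since $d\ge3$, the interior of $Q$ is connected.

Let $\cM$ be the disjoint union, over the scatterers, of the sets of outgoing unit vectors $(q,v)$ based on their boundaries. The billiard map $T:\cM\to\cM$ preserves the probability
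\[
d\mu=\frac{dq\,dp}{|\partial Q|\,|\mathbb B^m|},
\]
where $p$ is the tangential component of $v$ and $\mathbb B^m$ is the unit ball of $\R^m$. For $f:\cM\to\R$ we consider
\[
W_n(t):=\frac1{b_n}\sum_{j<\lfloor nt\rfloor}f\circ T^j,\qquad
b_n:=\begin{cases}n^{1/\alpha}&\text{if }\beta_*>d,\\ \sqrt{n\log n}&\text{if }\beta_*=d,\\ \sqrt n&\text{if }\beta_*<d.\end{cases}
\]

As in \cite{JPZ20}, we prove a limit theorem for an induced system and then lift it. Most of the work goes into showing that the induced system mixes fast. We use standard pairs \cite{CD09}, with densities measured by their total variation. The growth lemma keeps track of the directions in which a wave front has been strongly stretched. For disjoint balls in dimension three this idea is due to \cite{CCL26}, whose ``needles'' correspond to our fronts of rank one. We carry it out in all dimensions, and we show that a whole series of collisions in a cusp can be treated like one grazing collision. An integration by parts of the kind used for linear response \cite{Rue97} then gives both ergodicity and a rate of mixing, without invariant manifolds or towers.

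Section \ref{sec:main} states the results, and Section \ref{sec:top} reduces them to two theorems on an induced chain. Section \ref{sec:growth} contains the growth lemma. The two theorems are proved in Sections \ref{sec:mix} and \ref{sec:limit}. The geometric estimates inside a cusp are in the appendices. The letters $c,C$ denote positive constants which may change, and $a\asymp b$ means $cb\le a\le Cb$.

\section{Main results}\label{sec:main}

Let $f:\cM\to\R$ be H\"older with $\mu(f)=0$. At a cusp $P$, let $f_\pm$ be its restrictions to the upper and lower scatterers, and put
\[
f_P(p):=\tfrac12\Big[f_-\big(P,(p,\sqrt{1-|p|^2})\big)+f_+\big(P,(p,-\sqrt{1-|p|^2})\big)\Big],\qquad |p|\le1 .
\]
For $y\ne0$ and $|p|<1$, set $I:=H(y)\sqrt{1-|p|^2}$ and let $y(t)$ solve
\begin{equation}\label{ode}
\ddot y=-\nabla\Big(\frac{I^2}{2H^2}\Big)(y),\qquad y(0)=y,\quad \dot y(0)=p .
\end{equation}
The second derivative of $|y(t)|^2$ is at least $2$, so the integral
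\[
\Phi_{f,P}(y,p):=\int_{\R}f_P(\dot y(t))\,\frac{I}{H(y(t))^2}\,dt
\]
converges. It is homogeneous of degree $1-\beta_P$ in $y$. For $\beta_*\ge d$ we define
\begin{equation}\label{lambda}
\lambda_\pm:=\frac{2}{|\partial Q|\,|\mathbb B^m|}\sum_{P:\,\beta_P=\beta_*}\int_{\R^m\times\mathbb B^m}\frac{\bI\{\pm\Phi_{f,P}>1\}}{\Phi_{1,P}}\,dy\,dp .
\end{equation}
These numbers are finite by the proof of Lemma \ref{tails}. Their sum is positive unless all the functions $\Phi_{f,P}$ in \eqref{lambda} vanish identically.

\begin{theorem}[Functional stable limit theorem]\label{thm1}
Suppose $\beta_*>d$, so that $1<\alpha<2$. Let $\cY$ be the centred $\alpha$-stable L\'evy motion whose L\'evy measure gives mass $\lambda_+r^{-\alpha}$ to $(r,\infty)$ and $\lambda_-r^{-\alpha}$ to $(-\infty,-r)$. Then, under $\mu$, the finite-dimensional distributions of $W_n$ converge to those of $\cY$.

If $f$ does not change sign near each cusp of flatness $\beta_*$, then $W_n$ converges to $\cY$ in distribution in Skorokhod's $M_1$-topology. If $\lambda_++\lambda_->0$, it does not converge in the $J_1$-topology.
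\end{theorem}

\begin{theorem}[Brownian regimes]\label{thm2}
Suppose $\beta_*\le d$. Then, under $\mu$, $W_n$ converges in distribution, in the topology of locally uniform convergence, to a Brownian motion $\cY$ with some variance $\sigma_f^2\ge0$. If $\beta_*=d$, then $\sigma_f^2=\lambda_++\lambda_-$.
\end{theorem}

In particular, the logarithmic anomaly of touching discs disappears for touching balls. Another difference from the plane concerns skewness. In a planar cusp all solutions of \eqref{ode} agree up to scaling and time shift, so each cusp contributes a totally skewed law. For $d\ge3$, take $f_P(p)=\langle p,e\rangle$ with $e\ne0$. Then $\Phi_{f,P}$ is odd in $p$, and it is nonzero on weakly deflected orbits with direction close to $e$. This one cusp therefore contributes a nondegenerate symmetric stable law.

\section{Proofs of Theorems \ref{thm1} and \ref{thm2} using an induced chain}\label{sec:top}

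\subsection{The induced chain}
Fix a small $s_0$. A \emph{corner series} at $P$ is a maximal run of successive contacts with the two scatterers at $P$, one of which occurs at a distance in $(0,s_0]$ from $P$. By Proposition \ref{corner} it is finite, and only its first and last contacts can be tangential. As $s_0\to0$, it is confined to a shrinking neighbourhood of $P$, and its incoming and outgoing lines approach horizontal lines through $P$. Successive contacts not in a common series are a definite distance apart. Thus every trajectory is defined for all time (a tangent ray goes straight on), and has a bounded number of tangencies per unit time.

For every small $\delta_0$, each trajectory visits $Q_0:=\{q:\mathrm{dist}(q,\partial Q)\ge\delta_0\}$ with bounded gaps. In particular it does so on the flights just before and just after a corner series.

A \emph{screen} is a small closed ball of pairs $x=(u,p)$. Here $u$ lies in a fixed hyperplane and in the interior of $Q$, and $p$, with $|p|<1$, is the tangential component of a unit velocity crossing the hyperplane in a fixed sense. The flow between screens preserves $du\wedge dp$.

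Choose a finite union $\Sigma$ of disjoint screens and a smooth $\chi:\Sigma\to[0,1]$ vanishing near $\partial\Sigma$. We require that every oriented line through a point of $Q_0$ crosses the interior of $\{\chi=1\}$ within distance $\delta_0/2$ of that point. To arrange this, cover the unit vectors over $Q_0$ by finitely many flow boxes, cover their cross-sections by small screens, and slide each screen along the flow off those already chosen. We include a screen $\Sigma_0$, with $\chi\not\equiv0$ on it, all of whose rays next meet $\partial Q$ transversally and away from the cusps. Finally, we decrease $s_0$ so that $\Sigma$ is not crossed during a corner series.

Mark each crossing $x$ of $\Sigma$ independently with probability $\chi(x)$. This randomization avoids the discontinuities created by the boundary of an ordinary inducing set. The marked crossings form a Markov chain $(x_n)$, with kernel $\cK$ and stationary probability $\pi$ proportional to $\chi\,du\,dp$. We write $\P,\E$ for the stationary chain.

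\emph{Step $n$} is the trajectory from $x_n$ to $x_{n+1}$. Its duration lies between two positive constants. Its collisions either form one corner series or are bounded in number. Let $R_n$ be their number and $X_n$ the sum of $f$ over them. Let $\omega_n$ be the word listing the screen of $x_n$, the scatterers hit, and the screen of $x_{n+1}$, all lifted to $\R^d$ modulo a common translation. By invariance of the flux, $\bar R:=\E R_0<\infty$ and
\begin{equation}\label{kac}
\E\sum_{\text{collisions of step }0}\phi=\bar R\,\mu(\phi),\qquad\phi\in L^1(\mu).
\end{equation}
In particular $\E X_0=0$.

\begin{theorem}\label{thm:mix}
The map $T$ and the chain $(x_n)$ are ergodic. The sequence $(\omega_n)$ is absolutely regular, with coefficients $O(e^{-cn/\log n})$.
\end{theorem}

\begin{theorem}\label{thm:ind}
In all three regimes, $\big(b_n^{-1}\sum_{k<\lfloor nt\rfloor}X_k\big)_{t\ge0}$ converges in distribution, in the $J_1$-topology, to $(\cY_{\bar Rt})_{t\ge0}$.
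\end{theorem}

\subsection{Lifting}
\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
Start the billiard from $\mu$ and let $x_0$ be the first marked crossing. Its law is absolutely continuous with respect to $\pi$. For an ergodic system, a functional limit theorem persists under an absolutely continuous change of measure \cite{Zwe07}, so Theorem \ref{thm:ind} still holds.

Let $\mathsf n(k)$ be the number of steps completed before the $k$th collision. Then $\mathsf n(k)/k\to1/\bar R$ almost surely, and so
\[
\widetilde W_n(t):=b_n^{-1}\sum_{j<\mathsf n(\lfloor nt\rfloor)}X_j
\]
converges to $\cY$ in the $J_1$-topology. Now $b_n|W_n(t)-\widetilde W_n(t)|$ is at most $\|f\|_\infty$ times the number of collisions in the steps containing collisions $0$ and $\lfloor nt\rfloor$. This number is tight, by invariance of $\mu$. The finite-dimensional distributions therefore converge.

If $\beta_*\le d$, Lemma \ref{tails} gives $\max_{k\le Cn}R_k=o(b_n)$ in probability. Hence $W_n-\widetilde W_n\to0$ locally uniformly, which proves Theorem \ref{thm2}.

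Let $\beta_*>d$. The same lemma gives $\max_{k\le Cn}R_k=o(n)$, and shows that the maximum over steps other than series at the flattest cusps is $o(b_n)$. Under the sign condition, $W_n$ is therefore monotone during each step up to a uniform error $o(1)$. As in \cite{MZ15}, its $M_1$-distance to $\widetilde W_n$ tends to zero. Finally, the jumps of $W_n$ are $O(1/b_n)$, so any $J_1$-limit would be continuous.
\end{proof}

\section{Fronts and the growth lemma}\label{sec:growth}

\subsection{Hyperbolicity}
We recall the linearized dynamics (see \cite{BCST03,LW95}). At the $k$th collision, let $q_k$ be the position, $v_k$ the outgoing velocity, $\bn_k$ the unit normal pointing into $Q$, and $c_k:=\langle v_k,\bn_k\rangle$. Let $\kappa_k$ be the least principal curvature there and $\tau_k$ the length of the next flight.

For an infinitesimal variation of the trajectory, let $\xi_k$ be the displacement of $q_k$, and $\delta q$ the displacement orthogonal to $v$. The form $\cQ:=\langle\delta q,\delta v\rangle$ increases along a piece of trajectory by the \emph{energy}
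\begin{equation}\label{energy}
\cE=\sum_k\tau_k|\delta v_k|^2+\sum_k2c_k\,\mathrm{II}(\xi_k,\xi_k).
\end{equation}
Since $\frac d{dt}|\delta q|^2=2\cQ$, the function $|\delta q|^2$ is convex. On a convex wave front, $\delta v=\hat B\,\delta q$ with $\hat B\ge0$. A flight of length $\tau$ multiplies $\delta q$ by $\Id+\tau\hat B$, and replaces $\hat B$ by $\hat B(\Id+\tau\hat B)^{-1}\le1/\tau$. A collision adds to $\hat B$ the form $2c_k\mathrm{II}(\xi_k,\xi_k)$, whose eigenvalues lie in $[c_k\kappa_k,C\kappa_k/c_k]$.

\begin{lemma}\label{hyp}
There is $T_0$ such that $\sum c_k\kappa_k\ge c$ over every time interval of length $T_0$. Consequently, a convex wave front has $\hat B\ge c$ from time $T_0$ on, and expands exponentially.
\end{lemma}
\begin{proof}
By compactness, there are $T_1,\delta>0$ such that every segment of length $T_1$ penetrates a scatterer to depth $\delta$. So the velocity of any trajectory moves by at least $\delta/T_1$ within time $T_1$.

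Start outside a corner series. A collision outside the series turns $v$ by $2c_k\le C(s_0)c_k\kappa_k$. In a series, the horizontal velocity changes by at most $C\sum c_k\kappa_k$, and the initial vertical velocity is small with $s_0$. The number of series in time $T_1$ is bounded independently of $s_0$. Taking first $s_0$ and then $\sum c_k\kappa_k$ small would give a contradiction.

For the last assertion, the least eigenvalue $b$ of $\hat B$ satisfies $\dot b=-b^2$ between collisions, and jumps by at least $c_k\kappa_k$ at a collision.
\end{proof}

\subsection{Fronts and transports}
A \emph{front} $\nu$ consists of an $m$-manifold $W$, possibly disconnected, a $C^2$ map $x=(u,p)$ from $W$ to a finite union of screens, and a density $0\le\rho\in C^1_c(W)$. We require that $u$ be a local diffeomorphism, and that $B:=\partial p/\partial u$ be symmetric with $0\le B\le\bar B$. The constant $\bar B$ depends on the screens. The bound $\hat B\le1/\tau$ lets us fix it so large that all images considered below satisfy it.

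We also write $\nu$ for the measure $\rho\,du$ and for its image under $x$. With $\nabla$ the derivative along $W$ in the coordinate $u$, put
\[
M(\nu):=\int\rho\,du,\qquad Z(\nu):=\int|\nabla\rho|\,du,\qquad Y(\nu):=\int|\nabla B|\,d\nu,
\]
and $\|\nu\|:=M+Z+Y$. For a measure $\lambda$, let $\|\lambda\|$ be the infimum of $\liminf\|\nu_i\|$ over sequences of fronts tending to $\lambda$ in total variation.

A measure $g\,du\,dp$ with $0\le g\in C_c^1$ is an integral of fronts $\{p=\mathrm{const}\}$, whose norms integrate to at most $\|g\|_{W^{1,1}}$. Our estimates are linear in $\nu$, and we apply them to such integrals without comment.

A \emph{branch} is a $C^2$ map $F:x\mapsto x'$ between open subsets of screens, following a fixed sequence of transversal collisions. It maps fronts to fronts. The quantities $A:=\partial u/\partial u'$, $J:=|\det A|^{-1}$ and $B'$ are functions of $(x,B)$, and $|A|\le C$. The second variation of length gives
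\[
\langle B'V',V'\rangle=\min_V\big[\langle(B+B^s)V,V\rangle-2\langle V,\mathsf DV'\rangle+\langle B^uV',V'\rangle\big],
\]
with minimizer $V=AV'$. The matrices $B^s,B^u,\mathsf D$ depend only on $x$, and $\delta p=-B^s\delta u$ describes the variations with $\delta u'=0$. By Lemma \ref{hyp} in reversed time, $c\le B^s\le C$ whatever the length of the branch. At fixed $x$ we obtain
\begin{equation}\label{dB}
\delta B'=A^T\delta B\,A,\qquad\delta A=-(B+B^s)^{-1}\delta B\,A,\qquad\delta\log J=\tr\big((B+B^s)^{-1}\delta B\big).
\end{equation}

A \emph{transport} is a finite family of branches $F_i$ with $C^1$ weights $\varpi_i\ge0$ supported in their domains, such that $\sum\varpi_i\le1$. The family depends on a small cutoff parameter $\eta$, and all bounds are uniform in $\eta$. The image $\nu'$ of a front $\nu$ is the disjoint union of its images under the $F_i$, with densities $\rho'=\rho\varpi_i/J_i$. A transport \emph{represents} a passage of the billiard if, for every $\nu$, the image is dominated by the true one, itinerary by itinerary, and the missing mass tends to $0$ with $\eta$.

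A transport is \emph{tame} if there are $\eps_0>0$ and functions $\Gamma_i,\Lambda_i$ of $x$ such that
\begin{gather}
|\delta A|+|\delta B'|+|\delta\log J|\le\Gamma_i\,(|\delta x|+|\delta x'|),\qquad|\delta\varpi_i|\le\Lambda_i\,(|\delta x|+|\delta x'|),\label{tame1}\\
\sum_i\int(\varpi_i\Gamma_i^{1+\eps_0}+\Lambda_i)\,d\nu\le C\|\nu\|\qquad\text{for every front }\nu.\label{tame2}
\end{gather}
In \eqref{tame1}, $B$ is held fixed and $\delta x$ is \emph{any} tangent vector to the screen. By \eqref{dB}, on each branch
\begin{equation}\label{push}
\begin{gathered}
\big|J\nabla'\rho'-\varpi A^T\nabla\rho\big|\le\rho\,|A^T\nabla\varpi|+C\rho\varpi(\Gamma+|\nabla B|),\qquad|A^T\nabla\varpi|\le C\Lambda,\\
|\nabla'B'|\le|A|^3|\nabla B|+C\Gamma,\qquad|\nabla'A|\le C(\Gamma+|\nabla B|).
\end{gathered}
\end{equation}
Hence $\|\nu'\|\le C\|\nu\|$. Moreover, \eqref{tame2} gives, for every $\eps>0$,
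\begin{equation}\label{sub}
\sum_i\int\varpi_i\Gamma_i\,d\nu\le\eps\|\nu\|+C_\eps M(\nu).
\end{equation}

A composition of two tame transports is tame. Indeed, by \eqref{energy} and convexity of $|\delta q|^2$, a variation at the middle screen is bounded by its values at the two ends. By \eqref{dB} we may then take $\Gamma=C(\Gamma^{(1)}+\Gamma^{(2)}\circ F^{(1)})$, and use the product rule for $\Lambda$. Tameness is also preserved by multiplying the weights by fixed smooth functions.

\subsection{Tangencies and cusps}
Cut a finite piece of trajectory into \emph{legs} by small auxiliary screens orthogonal to it. A \emph{regular leg} has no tangency, and is a single branch with bounded $\Gamma$. A \emph{singular leg} is a short straight segment, of length $2\ell$, centred at a tangency which may be a cusp.

Near the tangency, write the scatterer as $\{\phi\le0\}$, where $\phi$ is the vertical distance to its boundary, with sign. Let $g(x)$ be the minimum of $\phi$ along the line of $x$ near the leg. At a cusp there are two such functions $g_\pm$, coming from $\phi_\pm=h_\pm(y)\mp z$. The minimizer is unique, so $g$ is $C^1$. Along a front on the entry screen,
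\begin{equation}\label{gradg}
\nabla g=(\Id+\ell B)\bn+o(1)
\end{equation}
as that screen shrinks, where $\bn$ is the normal at the tangency.

A cusp can scatter rays in any horizontal direction. We collect them on finitely many screens around $P$, using a fixed smooth partition of unity which gives weight one to the exit screen near the end of the leg. Fix a smooth nondecreasing $\vartheta$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. The following key estimate is proved in Appendix \ref{app:pass}.

\begin{lemma}\label{pass}
The passage along a singular leg is represented by a tame transport. It consists of the \emph{missing branch}, which is the free flight with weight $\vartheta(g/\eta)$ or $\vartheta(g_+/\eta)\vartheta(g_-/\eta)$, and of \emph{hitting branches}. As the entry screen shrinks, the hitting branches satisfy:
\begin{itemize}
\item[(a)] $\sum_i\int\Lambda_i\,d\nu\le o(1)\|\nu\|$;
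\item[(b)] $|A^T\nabla g|=o(1)$;
\item[(c)] $|A|=o(1)$ on rays which do not end in a given neighbourhood of the end of the leg.
\end{itemize}
\end{lemma}

It follows that $\cK$ is represented by a tame transport. To see this near a point of $\Sigma$, follow its trajectory to the next crossing of the interior of $\{\chi=1\}$ and compose the legs. Rays scattered by a cusp fly freely to $\{\chi=1\}$. The stopping probabilities are products of factors $\chi$ and $1-\chi$. A finite partition of unity on $\Sigma$ completes the construction.

\subsection{The growth lemma}
For a word $\bw$, let $\cK_\bw$ be the kernel $\cK^n$ restricted to the event $(\omega_0,\dots,\omega_{n-1})=\bw$.

\begin{proposition}\label{growth}
There is $\theta<1$ such that, for all $n$ and all fronts $\nu$ on $\Sigma$,
\[
\sum_\bw\|\nu\cK_\bw\|\le C\theta^n\|\nu\|+CM(\nu).
\]
\end{proposition}
\begin{proof}
\emph{Localization.} Fix a large $n$ and $\bar x\in\Sigma$. Follow the trajectory of $\bar x$ for a time $Cn$ exceeding the duration of $n$ steps. Cut it into $n'$ legs of length at most $1$, starting at times $t_j$ from screens $U_j$, with $U_0\subset\Sigma$. We arrange that the first leg is regular and that singular legs stay away from $\Sigma$. Put $\iota_j=1$ if leg $j$ is singular and $\iota_j=0$ otherwise. Then $\sum\iota_j\le Cn$.

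If the screens are small, Lemma \ref{hyp} gives $|A|\le\theta_j$ from $U_j$ to $U_{j+1}$, where
\[
\Theta_j:=\prod_{i<j}\theta_i\le Ce^{-ct_j}.
\]
This uses only the collisions on regular legs, so it also holds for rays which ignore the scatterers on singular legs. Below, $C'$ may depend on $n$ and on the legs, while $C$ may not.

For a small $\gamma$, put $\gamma_k:=\gamma^{(n'+2)^{m-k}}$, $0\le k\le m$. The constants $C'$ do not depend on $\gamma$. Shrink the screens, starting with the last, so that all terms $o(1)$ in \eqref{gradg} and Lemma \ref{pass} are at most $\gamma_0$. After leg $j$, multiply by a smooth cutoff supported in $U_{j+1}$. We arrange that it equals one on the image of $U_j$, except on some rays scattered by a cusp, on which $|A|\le\gamma_0$. We say that the mass removed \emph{escapes}.

Let $\nu$ be a front on $U_0$ and $\nu_j$ its image on $U_j$. Call a term \emph{of lower order} if, for every $\eps>0$, it is at most
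\[
\eps Z(\nu)+C_\eps(Y(\nu)+M(\nu)),
\]
where $C_\eps$ may depend on everything except $\nu$ and $\eta$. We write $\lesssim$ for an inequality up to such terms. By \eqref{push} and \eqref{sub}, all the integrals of $1$, $\Gamma$, $|\nabla B|$ and $|\nabla' A|$ arising below are of lower order.

\emph{The cost of a cut.} Suppose $e$ is a fixed unit vector such that $\partial_eg\ge\frac a2|\nabla g|$ on a front. Integration by parts gives
\begin{equation}\label{trace}
\int\rho\,|\nabla\vartheta(g/\eta)|\,du\le\frac2a\int\rho\,\partial_e\vartheta(g/\eta)\,du\le\frac2a\int|\partial_e\rho|\,du .
\end{equation}
Using this directly on $\nu_j$ would lose a constant factor at each tangency. We use it instead on larger fronts with fewer cuts.

\emph{Virtual fronts.} We construct a finite family of fronts on each $U_j$. Each member carries a subspace $E\subset\R^m$, whose dimension is its \emph{rank}. With $\Pi_E$ the orthogonal projection, put $Z_E:=\int|\Pi_E\nabla\rho|\,du$. We start with $\nu$ and $E=\{0\}$.

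After each leg, we split the image under each branch by a smooth partition of unity in the variables $(A,B')$. On each piece these are within $\gamma_0$ of constants $(A_0,B_0')$. The cost of the splitting is of lower order. Unless stated otherwise, a piece keeps the rank $k$ of its parent and receives a $k$-dimensional subspace $E'\subset A_0^{-1}(E)$.

Before a singular leg, \eqref{gradg} shows that each member has a unit vector $e_*$ with $\nabla g/|\nabla g|=\pm e_*+O(\gamma_0)$. There are two cases.
\begin{itemize}
\item If $|\Pi_Ee_*|\ge\gamma_k$, we apply the transport of Lemma \ref{pass}. By \eqref{trace} with $e\in E$, the cuts cost at most $4Z_E/\gamma_k$.
\item If $|\Pi_Ee_*|<\gamma_k$, then $k<m$. We replace the weight of the missing branch by $1$, so that a whole copy of the front passes through without a cut. The hitting pieces receive rank $k+1$, as follows. Let $\Pi_*$ be the projection onto $e_*^\perp$. The space $\Pi_*E$ has codimension $m-1-k$ in $e_*^\perp$, so there is $E'$ of dimension $k+1$ with $\Pi_*A_0E'\subset\Pi_*E$. By Lemma \ref{pass}(b), $A$ maps unit vectors of $E'$ to within $C'\gamma_k$ of $E$.
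\end{itemize}
For each sequence of branches, the sum of the virtual densities dominates the density of $\nu_j$.

Let $\sZ_{j,k}$ and $\sE_{j,k}$ be the sums of $Z$ and $Z_E$ over the members of rank $k$ on $U_j$, and let $\sZ_j:=\sum_k\sZ_{j,k}$. We have $\sE_{j,0}=0$, and we put $\sZ_{j,-1}:=0$. From \eqref{push} and Lemma \ref{pass}(a),
\begin{align*}
\sZ_{j+1,k}&\lesssim\theta_j(\sZ_{j,k}+\iota_j\sZ_{j,k-1})+C'(\sE_{j,k}/\gamma_k+\gamma_0\sZ_j),\\
\sE_{j+1,k}&\lesssim C'(\sE_{j,k}/\gamma_k+\sE_{j,k-1}+\gamma_{k-1}\sZ_j)\qquad(k\ge1).
\end{align*}
Since $\gamma_{k-1}=\gamma_k^{n'+2}$, induction on $j\le n'$ gives
\[
\sZ_j\lesssim C'Z(\nu),\qquad\sE_{j,k}\lesssim C'\gamma_{k-1}\gamma_k^{-j}Z(\nu).
\]
In particular $\sE_{j,k}/\gamma_k\lesssim C'\gamma Z(\nu)$. Up to this error, the first inequality is Pascal's recursion, and $k\le m$. Therefore
\[
\sZ_j\lesssim(Cn^m\Theta_j+C'\gamma)Z(\nu).
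\]

\emph{The true front.} By domination, and by \eqref{trace} with $e=\pm e_*$ on each virtual member, the cuts of $\nu_j$ cost at most $4\sZ_j$. Hence
\[
Z(\nu_{j+1})\lesssim\theta_j\big(Z(\nu_j)+4\iota_j\sZ_j\big)+C'\gamma Z(\nu_j),
\]
and so $Z(\nu_j)\lesssim(Cn^{m+1}\Theta_j+C'\gamma)Z(\nu)$.

The escaping fronts have norm $\lesssim C'\gamma Z(\nu)$, by Lemma \ref{pass}(a),(c). We carry them to the $n$th mark by tame transports which do not depend on $\gamma$. Every other ray receives its $n$th mark at one of at most $Cn$ crossings. Each of these is reached by a regular branch, with $|A|\le C$, from some $U_j$ with $t_j\ge cn-1$. The marking probabilities have bounded gradient along the fronts, so their derivatives contribute terms of lower order.

We have obtained a tame transport representing $\cK^n$ on $U_0$, whose image satisfies
\[
Z(\nu')\lesssim(Cn^{m+2}e^{-cn}+C'\gamma)Z(\nu).
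\]

\emph{Conclusion.} Choose $n$ large, then $\gamma$ small for each $\bar x$, and then a finite partition of unity on $\Sigma$. For every front on $\Sigma$ and every $\eps>0$ we get
\[
Z(\nu')\le\tfrac14Z(\nu)+C_1(Y(\nu)+M(\nu)),\qquad Y(\nu')\le\tfrac14Y(\nu)+\eps\|\nu\|+C_\eps M(\nu).
\]
The second inequality comes from \eqref{push}, \eqref{sub} and $|A|\le Ce^{-cn}$. Take $K=8C_1$ and $\eps$ small. The equivalent norm $\|\cdot\|_K:=Z+KY+M$ then satisfies $\|\nu'\|_K\le\frac12\|\nu\|_K+CM(\nu)$.

The word is constant on each branch. Letting $\eta\to0$ gives
\[
\sum_\bw\|\nu\cK_\bw\|_K\le\tfrac12\|\nu\|_K+CM(\nu)
\]
for this $n$. By lower semicontinuity this extends to all measures of finite norm, so it can be iterated. Tameness of $\cK$ handles the remaining steps.
\end{proof}

\section{Proof of Theorem \ref{thm:mix} (ergodicity and mixing)}\label{sec:mix}

\subsection{Translating a front}
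Increase $\theta<1$, if necessary, so that convex wave fronts expand by at least $c\theta^{-k}$ in $k$ steps. Let $\cT$ be the class of functions on $\Sigma$ of the form
\[
\psi(x)=\E_x\Psi(\omega_0,\dots,\omega_{l-1},x_l),\qquad l\ge1,\quad|\Psi|\le1,\quad|D_{x_l}\Psi|\le\theta^{-l},
\]
where $\Psi$ is $C^1$ in $x_l$ and $\E_x$ refers to the chain started at $x$. Note that $\cK\cT\subset\cT$.

\begin{lemma}\label{shift}
If $\lambda$ is carried by $\supp\chi$, $\psi\in\cT$, and $e\in\R^{2m}$ is small, then
\[
\Big|\int\big(\psi(x+e)-\psi(x)\big)\,d\lambda\Big|\le C|e|\,\|\lambda\|.
\]
\end{lemma}
\begin{proof}
It suffices to treat a front $\nu$ carried by a small neighbourhood of $\supp\chi$. Its translate $\nu_s$ by $se$, $0\le s\le1$, is a front of the same norm. Compose $l$ copies of the transport representing $\cK$. Then $\nu_s(\psi)$ is the limit, as $\eta\to0$, of the sum over the branches of
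\[
\mathcal I(s):=\int_W\rho\,\varpi\,\Psi\,du ,
\]
where $\varpi$ and $\Psi$ are evaluated along the orbit of $x+se$.

Fix a branch. Let $\mathcal V=\partial_s+\Xi$, with $\Xi$ tangent to $W$, be the vector field which keeps the final position $u_l$ constant. It preserves $du_l\,ds=J\,du\,ds$, so $\dv\Xi=-\mathcal V\log J$. The integrand has compact support in the domain of the branch. Hence
\begin{equation}\label{ibp}
\mathcal I'(s)=\int_W\big[\mathcal V(\rho\varpi\Psi)-\rho\varpi\Psi\,\mathcal V\log J\big]\,du .
\end{equation}

Write $e=(e_u,e_p)$. Then $(B+B^s)\Xi=-e_p-B^se_u$, so $|\Xi|\le C|e|$. In reversed time, the variation $\mathcal V$ is tangent to the wave emitted from $u_l$. Therefore $|\mathcal Vx_k|\le C\theta^k|e|$ for $0\le k\le l$, and $|\mathcal V\Psi|\le C|e|$.

The function $\log J$ is the sum of the logarithmic Jacobians of the steps. By \eqref{dB}, the sum over all steps after a given one has bounded derivative with respect to the matrix $B$ entering them. The chain rule and \eqref{tame1} give
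\[
|\mathcal V\log J|\le C|e|\Big(|\nabla B|+\sum_{k<l}\theta^k\Gamma_{i_k}(x_k)\Big),\qquad|\mathcal V\varpi_{i_k}(x_k)|\le C|e|\theta^k\Lambda_{i_k}(x_k),
\]
where $i_k$ is the branch used in step $k$. Insert these bounds in \eqref{ibp} and sum over the branches, recalling that the weights of each step add up to at most $1$. By \eqref{tame2} and Proposition \ref{growth},
\[
\sum|\mathcal I'(s)|\le C|e|\Big(\|\nu\|+\sum_k\theta^k\|\nu_s\cK^k\|\Big)\le C|e|\,\|\nu\|.\qedhere
\]
\end{proof}

\subsection{Ergodicity}
Let $\mathcal A\subset\Sigma$ be the trace of a Borel set invariant under the flow. We first show that it has finite perimeter in $\Sigma':=\{\chi>1/2\}$.

Take smooth $g_j:\Sigma\to[0,1]$ tending to $\bI_{\mathcal A}$ in $L^1$. If $n_j\ge1$ is large enough, then $\psi_j:=\cK^{n_j}g_j\in\cT$, and by Proposition \ref{growth} the measure $\lambda_j:=(g_j\pi)\cK^{n_j}$ has total norm at most $C$. By invariance, $\lambda_j\to\bI_{\mathcal A}\pi$ in total variation. Also $\psi_j\to\bI_{\mathcal A}$ in Lebesgue measure on $\Sigma$, because $\mathrm{Leb}\,\cK\ll\pi$. Apply Lemma \ref{shift} to $\lambda_j,\psi_j$, pass to the limit, and repeat for the complement of $\mathcal A$. This gives
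\[
\int\chi(x)\,|\bI_{\mathcal A}(x+e)-\bI_{\mathcal A}(x)|\,dx\le C|e| .
\]
So the perimeter measure $\mathfrak m:=|D\bI_{\mathcal A}|$ is finite on $\Sigma'$.

We claim that $\mathfrak m=0$. Let $\mathsf v(x)$ be the vector which is symplectically dual to the unit conormal of $\mathcal A$. The points whose forward orbit has a tangency lie on countably many $C^1$ hypersurfaces, namely preimages under branches of sets $\{g=0\}$. This includes the orbits through a cusp. For such a hypersurface, the dual of the conormal is the variation with $\delta q=0$ and $\delta v$ parallel to $\bn$ at the tangency. By \eqref{energy} it has $\cQ<0$ at all earlier times.

At $\mathfrak m$-almost every point of a $C^1$ hypersurface, the normal of $\mathcal A$ is normal to that hypersurface \cite[Theorem 3.77]{AFP00}. Hence $\mathfrak m$-almost every point of $\Sigma^+:=\{\cQ(\mathsf v)\ge0\}$ has a forward orbit without tangencies.

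Let $F^n$ be the $n$th return to $\Sigma'$. It is injective, and on these orbits it is given by countably many symplectic branches preserving $\mathcal A$. A change of variables yields
\[
\int_{\Sigma^+}|DF^n\,\mathsf v|\,d\mathfrak m\le\mathfrak m(\Sigma').
\]
A nonzero variation with $\cQ\ge0$ is, an instant later, tangent to a convex wave front. So the integrand tends to infinity, and $\mathfrak m(\Sigma^+)=0$. Time reversal treats $\{\cQ(\mathsf v)\le0\}$, and the claim follows.

Thus $\bI_{\mathcal A}$ is locally constant almost everywhere on $\Sigma'$. The indicator of the invariant set is then locally constant almost everywhere over $Q_0$. As $\delta_0$ can be arbitrarily small and the interior of $Q$ is connected, the flow and $T$ are ergodic.

If $\cK g=g$ in $L^2(\pi)$, then $g(x_1)=g(x_0)$ almost surely. So $g$ is constant along almost every trajectory, and hence constant. This proves ergodicity of the chain.

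Almost every trajectory crosses $\{1/3<\chi<2/3\}$ infinitely often. For two independent markings of it, the difference between the numbers of marks is a time-changed simple random walk, and so reaches $1$. Using the same marks from then on shows that $\cK^{n+1}(x,\cdot)-\cK^n(x,\cdot)\to0$ in total variation for almost every $x$. The range of $\Id-\cK$ is dense among the centred functions in $L^2(\pi)$. Therefore
\begin{equation}\label{qual}
\cK^ng\to\pi(g)\quad\text{in }L^1(\Sigma,\mathrm{Leb})\qquad\text{for every bounded }g .
\end{equation}

\subsection{The rate}
Let $D(n)$ be the supremum of $|\nu(\cK^n\psi)-M(\nu)\pi(\psi)|$ over $\psi\in\cT$ and fronts with $\|\nu\|\le1$. It is nonincreasing.

Let $\varphi_\eps$ be an even mollifier on $\R^{2m}$ at scale $\eps$, and take $k\le C\log(1/\eps)$ with $\theta^k\le\eps$. The signed measure $\lambda:=(\nu-M(\nu)\pi)\cK^{n+k}$ has mass zero. Define $g:=(\cK^{n+k}\psi)*\varphi_\eps-\pi(\psi)$ on the $\eps$-neighbourhood of $\supp\chi$, and $g:=0$ elsewhere. By Lemma \ref{shift} and Proposition \ref{growth},
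\begin{equation}\label{split}
\lambda(\cK^{n+k}\psi)=\lambda(g*\varphi_\eps)+O(\eps).
\end{equation}
Note that $\cK^k(g*\varphi_\eps)\in C\|g\|_\infty\cT$.

First fix $\eps$. By Lemma \ref{shift}, up to another error $O(\eps)$, the right side of \eqref{split} is the integral of $\cK^{n+k-1}(g*\varphi_\eps)$ against the mollification of $(\nu-M(\nu)\pi)\cK$. This mollification is bounded and has integral zero. The functions $g*\varphi_\eps$ lie in a compact subset of $C(\Sigma)$. So \eqref{qual} gives $\lim D(n)\le C\eps$, and hence $D(n)\to0$.

Next, a translate of $\varphi_\eps$ has mass $1$ and total norm $O(1/\eps)$. After $k$ steps its norm is $O(1)$, so $\|g\|_\infty\le CD(n)$. The definition of $D(n)$ also gives $|\lambda(g*\varphi_\eps)|\le CD(n)\|g\|_\infty$. Thus
\[
D(2n+2k)\le C_2\big(\eps+D(n)^2\big).
\]
Choose $n_0$ with $2C_2D(n_0)\le e^{-1}$. Using $\eps=(e^{-2^j}/2C_2)^2$ at stage $j$, we find $n_{j+1}\le2n_j+C2^j$ with $2C_2D(n_j)\le e^{-2^j}$. Then $n_j=O(j2^j)$, so $D(n)=O(e^{-cn/\log n})$.

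Finally, the indicator of an event depending on finitely many $\omega_j$, $j\ge0$, is an admissible $\Psi$. The total variation distance between the joint law of $(\omega_{-l},\dots,\omega_{-1})$ and $(\omega_j)_{j\ge n}$ and the product of their laws is therefore at most $CD(n)$, by Proposition \ref{growth} applied to the fronts composing $\pi$. This is uniform in $l$, and Theorem \ref{thm:mix} is proved.\qed

\section{Proof of Theorem \ref{thm:ind} (limit theorem for the induced chain)}\label{sec:limit}

\subsection{Tails}
\begin{lemma}\label{tails}
If $\beta_*<d$, then $R_0\in L^{2+c}$ for some $c>0$. If $\beta_*\ge d$, then $\P(R_0>r)=O(r^{-\alpha})$, the cusps with $\beta_P<\beta_*$ contribute $O(r^{-\alpha-c})$ to this probability, and
\[
r^\alpha\,\P(\pm X_0>r)\to\bar R\lambda_\pm .
\]
\end{lemma}
\begin{proof}
Fix a cusp of flatness $\beta$, and put $\eps:=r^{-1/(\beta-1)}$. By Proposition \ref{corner}, a collision $(y,p)$ in a series of length $N\ge cr$ satisfies
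\begin{equation}\label{dom}
\sqrt{1-|p|^2}\,|y|^\beta\le C\eps^\beta .
\end{equation}
The $\mu$-measure of this set is at most $C\int_{|y|\le1}\min(1,(\eps/|y|)^{2\beta})\,dy$. Apply \eqref{kac} with $\phi=\bI_{\{N>r\}}/N$. The cusp contributes at most
\[
Cr^{-1-\min(m,2\beta)/(\beta-1)}\log r
\]
to $\P(R_0>r)$, and the logarithm is absent unless $m=2\beta$. This proves all the upper bounds.

Now let $\beta=\beta_*\ge d$. Consider the series through the collision $(\eps y,p)$, with $y\ne0$ and $|p|<1$ fixed. Rescale length and time by $\eps$. By \eqref{cusp}, the recursion \eqref{two} becomes a consistent Euler scheme, with steps of order $\eps^{\beta-1}$, for
\[
\dot y=p,\qquad\dot p=a^2\nabla H/H,\qquad\dot a=-a\langle p,\nabla H\rangle/H .
\]
Here $aH=I$ is conserved, so this system is \eqref{ode}. There are asymptotically $rI/H^2$ collisions per unit of rescaled time, alternately on the two walls. By Proposition \ref{corner}(3), at most $CrK^{1-2\beta}$ collisions occur at distance more than $K\eps$ from $P$. Hence $N/r\to\Phi_{1,P}(y,p)$, and the sum $S$ of $f$ over the series satisfies $S/r\to\Phi_{f,P}(y,p)$.

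Apply \eqref{kac} with $\phi=\bI_{\{\pm S>r\}}/N$. The change of variables produces the factor $\eps^m/r=r^{-\alpha}$, once for each wall. The rescaled integrand is bounded, and by \eqref{dom} it is supported in a fixed set. That set has finite volume because $2\beta>m$. The level sets $\{\Phi_{f,P}=\pm1\}$ are null by homogeneity. Dominated convergence gives \eqref{lambda}.
\end{proof}

\subsection{Long series do not cluster}
\begin{lemma}\label{joint}
If $\beta_*\ge d$, there is $\alpha'>\alpha$ such that $\sup_{k\ge1}\E(R_0R_k)^{\alpha'/2}<\infty$.
\end{lemma}
\begin{proof}
We first prove that $\P(R_0>r,R_k>r)\le Cr^{-\alpha-c}$. By Lemma \ref{tails}, we may assume that both steps are series at cusps of flatness $\beta=\beta_*$. Put $\eps:=r^{-1/(\beta-1)}$ and $s:=\eps^{\beta/(2\beta-1)}\ge\eps$. By Proposition \ref{corner}, the line leaving the first series has slope $O(s^{\beta-1})$. It has a segment of length $\eps$ in the box $\{|y|\le C\eps,\ |z|\le Cs^\beta\}$.

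From each point $q$ of this box, emit a spherical wave whose angular density is a smooth bump in the slope, of width $O(s^{\beta-1})$ and equal to $1$ on these slopes. Its trace on the nearby screens, multiplied by $\chi$, is a front of bounded norm. Integrate these fronts against $C\eps^{-1}dq$. The result dominates the law of $x_1$ on the event that step $0$ is such a series, and has total norm $O(\eps^{m-1}s^\beta)$.

By Proposition \ref{growth}, the same bound on the norm holds $k-1$ steps later. To enter the second series, a ray must fly to the entry screen of one of finitely many singular legs and satisfy $|g_+|\le Cs^\beta$ or $|g_-|\le Cs^\beta$. By \eqref{slab}, the joint probability is at most $C\eps^{m-1}s^{2\beta}=Cr^{-\alpha}s$, as required.

For $r\le r'$, both $\P(R_0>r,R_k>r')$ and $\P(R_0>r',R_k>r)$ are now at most $C\min(r^{-\alpha-c},r'^{-\alpha})$. This is at most $C(rr')^{-\alpha/2-c'}$ for some $c'>0$. Integration finishes the proof.
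\end{proof}

\subsection{Approximation by words}
\begin{lemma}\label{approx}
Let $X_0^{(L)}:=\E(X_0\mid\omega_{-L},\dots,\omega_L)$. Then $\E|X_0-X_0^{(L)}|\le Ce^{-L^{1/5}}$.
\end{lemma}
\begin{proof}
Take two trajectories with the same words in this window, lifted so that they hit the same scatterers. The quantity $\cQ_k:=\langle q_k-q_k',v_k-v_k'\rangle$ is bounded. By the law of reflection and convexity,
\begin{align*}
\cQ_{k}-\cQ_{k-1}&=\tfrac12(\tau_{k-1}+\tau_{k-1}')|v_{k-1}-v_{k-1}'|^2+2\langle c_k\bn_k-c_k'\bn_k',q_k-q_k'\rangle\\
&\ge\tfrac12\tau_{k-1}|v_{k-1}-v_{k-1}'|^2+c\,c_k|q_k-q_k'|^{\beta_*}.
\end{align*}
Suppose collision $k$ of the first trajectory follows a mark on $\Sigma_0$. Then $c_k$ and $\tau_k$ are bounded below, and the exponent $\beta_*$ can be replaced by $2$. So $\cQ_{k+1}-\cQ_{k-1}\ge c|\cQ_k|$.

Each half of the window contains at least $cL^{1/3}$ such collisions, outside an event of probability $O(e^{-L^{1/4}})$. To see this, apply Theorem \ref{thm:mix} to $L^{1/3}$ groups of $L^{1/3}$ times, spaced $L^{1/3}$ apart.

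Along these collisions, positive values of $\cQ$ grow geometrically in the future, and negative values grow geometrically in the past. Since $\cQ$ is bounded, every collision of step $0$ satisfies
\[
\tau_k|v_k-v_k'|^2+c_k|q_k-q_k'|^{\beta_*}\le Ce^{-cL^{1/3}} .
\]
By Proposition \ref{corner}, $\mu(\tau_kc_k\le t)\le Ct^c$. The lemma now follows from H\"older continuity and \eqref{kac}, using $R_0\in L^{1+c}$ on the exceptional event.
\end{proof}

\subsection{Convergence in distribution}
We use Bernstein's blocks. Let $L:=\lceil(\log n)^6\rceil$, and cut the integers into alternating blocks of lengths $L^2$ and $3L$. By Lemma \ref{approx}, Theorem \ref{thm:mix} and Berbee's coupling lemma \cite{Ber79}, the sums over the first $O(n)$ long blocks can be replaced by independent copies. The total absolute error tends to zero in probability. The same is true of the short blocks.

For arrays which are i.i.d.\ in each row, convergence of the row sums implies $J_1$-convergence to the corresponding L\'evy process \cite[Theorem 16.14]{Kal02}. Let $S:=X_0+\dots+X_{l-1}$, with $l\in\{3L,L^2\}$. We shall prove that
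\begin{equation}\label{cf}
\frac nl\big(\E e^{itS/b_n}-1\big)\to\log\E e^{it\cY_{\bar R}} .
\end{equation}
The long blocks then give the required limit, and the short blocks give zero.

This suffices for the theorem. Indeed, by Lemma \ref{joint}, or by Lemma \ref{tails} when $\beta_*<d$, with probability tending to one no two indices $k\le Cn$ within distance $2L^2$ both have $R_k>b_n/L^3$. In each pair of blocks, the absolute values of all terms but one then add up to $O(b_n/L)$. So the full process is $J_1$-close to the block process.

\emph{The case $\beta_*<d$.} The covariances of $(X_k)$ are summable, by Lemmas \ref{tails} and \ref{approx}, Theorem \ref{thm:mix} and interpolation. So $\E S^2/l$ has a limit, which we call $\bar R\sigma_f^2$. Since $\E|S|^{2+c}\le Cl^{2+c}$, Taylor's formula gives \eqref{cf}.

\emph{The case $\beta_*>d$.} For $l=1$, \eqref{cf} is the classical consequence of Lemma \ref{tails} and $\E X_0=0$. For real $t_k$,
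\begin{equation}\label{prod}
\Big|e^{i\sum t_k}-1-\sum_k(e^{it_k}-1)\Big|\le\sum_{j<k}|e^{it_j}-1|\,|e^{it_k}-1| .
\end{equation}
Take $t_k=tX_k/b_n$, and $\alpha'\le2$ in Lemma \ref{joint}. The right side has expectation $O(l^2b_n^{-\alpha'})=o(l/n)$, which proves \eqref{cf}.

\emph{The case $\beta_*=d$.} Again \eqref{cf} holds for $l=1$, with $\sigma_f^2=\lambda_++\lambda_-$. Let $K$ be a large power of $L$. Write $X_k=X_k'+X_k''$, where $X_k'$ is $\max(-K,\min(X_k,K))$ minus its mean, and split $S=S'+S''$ accordingly.

The covariances of $(X_k')$ are at most $C\min(\log K,K^2e^{-k^c})$. Hence $\E S'^2\le l(\log K)^C=o(l\,b_n^2/n)$. For any random variable $U$,
\[
\big|\E e^{it(U\pm S')/b_n}-\E e^{itU/b_n}\big|\le\frac{t^2\E S'^2}{b_n^2}+\frac{|t|\,\|S'\|_2}{b_n}\,\big|2-2\E e^{itU/b_n}\big|^{1/2}.
\]
So \eqref{cf} holds for $S$ if and only if it holds for $S''$, including when $l=1$. Lemma \ref{joint} gives $\E|X_0''X_k''|\le CK^{-c}$ for $k\ge1$. The error in \eqref{prod} for $S''$ is therefore $O(l^2K^{-c}/b_n^2)=o(l/n)$. This proves \eqref{cf} and Theorem \ref{thm:ind}.\qed

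\appendix
\section{The corner series}\label{app:corner}

Fix a cusp $P=0$ of flatness $\beta$, and consider only its two scatterers. A trajectory meets them alternately. Write $y_k$ for the horizontal position of contact $k$, and set
\[
s_k:=|y_k|,\qquad w_k:=c_k/s_k^{\beta-1}.
\]
Let $p_k$ be the horizontal velocity after contact $k$, and $a_k>0$ the vertical speed between contacts $k$ and $k+1$. As in the planar case \cite{CM07,JPZ20}, the analysis rests on an adiabatic invariant.

\begin{proposition}\label{corner}
If $s_0$ is small, a corner series has finitely many contacts, say $1,\dots,N$. With $\sigma:=s_1$ and $s_{\min}:=\min s_k$, the following hold.
\begin{itemize}
\item[(1)] $s_{k+1}\asymp s_k\le C\sigma$, $s_N\asymp\sigma$, and $w_1,w_N\le C$. The incoming and outgoing lines have slope $O(\sigma^{\beta-1})$.
\item[(2)] For $1\le k<N$, $\tau_k\asymp s_k^\beta/a_k\le Cs_k$ and $a_ks_k^\beta\asymp\sigma^{2\beta-1}$. For $1<k<N$, $c_k\asymp a_{k-1}\asymp a_k$.
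\item[(3)] For $r>0$, $\sum_{1\le k<N,\,s_k\le r}\tau_k\le Cr$ and $\#\{k:s_k\ge r\}\le C(\sigma/r)^{2\beta-1}$.
\item[(4)] $\sigma^{2\beta-1}\le Cs_{\min}^\beta$ and $N\le Cs_{\min}^{1-\beta}$. The outgoing line contains a point with $|y|\le Cs_{\min}$ and $|z|\le C\sigma^\beta$.
\end{itemize}
\end{proposition}
\begin{proof}
\emph{Single flights.} Each of $q_k,q_{k+1}$ lies on the outer side of the tangent plane at the other. By strict convexity, if one of them is near $P$ then so is the other. Since $\langle\nabla h_\pm(y),y\rangle-h_\pm(y)\ge c|y|^\beta$, we get $cs_k^\beta\le Cs_{k+1}^\beta+Cs_k^{\beta-1}s_{k+1}$, and the symmetric inequality. So $s_{k+1}\asymp s_k$ and $\tau_k\le Cs_k$. Also
\begin{equation}\label{flight}
a_k\tau_k=h_\pm(y_k)+h_\mp(y_{k+1})\asymp s_k^\beta,
\end{equation}
so $\varrho_k:=\tau_k/s_k\asymp s_k^{\beta-1}/a_k$ is bounded.

At a contact between two such flights, the law of reflection reads
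\begin{equation}\label{refl}
a_k-a_{k-1}=-\langle\nabla h_\pm(y_k),p_{k-1}+p_k\rangle,\qquad p_k-p_{k-1}=(a_{k-1}+a_k)\nabla h_\pm(y_k).
\end{equation}
Since $c_k\asymp a_{k-1}+a_k$, this gives $c_k\asymp a_{k-1}\asymp a_k$. At any contact, both adjacent half-lines move towards the opposite wall with vertical speed $c_k+O(s_k^{\beta-1})$. If $w_k$ is large, both reach that wall. So $w_k\le C$ at a first or last contact.

As $P$ belongs to both scatterers, $\langle\bn_k,q_k\rangle\ge0$. Hence $\frac{d^2}{dt^2}|q|^2\ge2$ in the sense of distributions. The times at which $|q|\le r$ thus form an interval of length at most $2r$. This gives the first bound in (3), and $s_i\le C\max(s_j,s_k)$ for $j\le i\le k$.

\emph{The invariant.} Evaluate $h$ and $\nabla h$ at $y_k$. From \eqref{flight} and \eqref{refl},
\begin{equation}\label{two}
\begin{aligned}
y_{k+2}-y_k&=2hp_k/a_k+O(s_k\varrho_k^2),\\
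p_{k+2}-p_k&=2a_k\nabla h+O(a_ks_k^{\beta-1}\varrho_k),\\
a_{k+2}-a_k&=-2\langle\nabla h,p_k\rangle+O(a_k\varrho_k^2).
\end{aligned}
\end{equation}
Put $I_k:=a_kh(y_k)\ge cs_k^{2\beta-1}$. The first-order terms cancel, so $I_{k+2}-I_k=O(I_k\varrho_k^2)=O(s_k^{2\beta-2}\tau_k)$. Also $I_{k+1}-I_k=O(s_k^{2\beta-1})$. On any stretch of the series in a small fixed neighbourhood of $P$, summation gives
\begin{equation}\label{adia}
|I_j-I_k|\le C_3\max(s_j,s_k)^{2\beta-1}.
\end{equation}

We claim that $I_j\asymp I_k$. Suppose $s_k\le s_j$ and, by reversibility, $j<k$. By \eqref{adia} it suffices to prove $I_k\ge cs_j^{2\beta-1}$. Let $i\in[j,k]$ be the first index with $I_i\ge2C_3s_i^{2\beta-1}$, or $i=k$ if there is none. Then $I_k\ge cs_i^{2\beta-1}$: this is clear if $s_k\ge s_i$, and follows from \eqref{adia} otherwise. It remains to show that $s_i\ge cs_j$.

Suppose that $s_i<\delta^2s_j$ with $\delta$ small. Let $i'$ be the first index after $j$ with $s_{i'}<\delta s_j$; then $i'<i$. For $j\le l\le i$ we have $a_l\asymp s_l^{\beta-1}$ and $\tau_l\asymp s_l$. Take $j<l\le i'$. Between contacts $l$ and $i$, the elapsed time is $O(s_l)$, and $p$ changes by $O(s_l^{2\beta-2})$. So the half-line from $y_l$ with direction $p_{l-1}+p_l$ passes within $C(\delta+s_l^{2\beta-2})s_l$ of the origin. There $h_\pm$ is smaller than at $y_l$. By convexity and \eqref{refl}, $a_l>a_{l-1}$. Thus
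\[
cs_j^{\beta-1}\le a_j\le a_{i'}\le C(\delta s_j)^{\beta-1},
\]
which is false for small $\delta$. The claim is proved.

\emph{Consequences.} We have $cs_k^{2\beta-1}\le I_k\le Cs_k^\beta$. For small $s_0$, the claim shows that the series stays in the fixed neighbourhood, and that $s_k$ and $\tau_k$ are bounded below along it. Its duration is bounded, so it is finite. Since $w_1,w_N\le C$, we get $I_k\asymp s_1^{2\beta-1}\asymp s_N^{2\beta-1}$. This proves (1) and (2).

Now $\tau_k\sigma^{2\beta-1}s_k^{-2\beta}\asymp1$. Summing over dyadic ranges of $s_k$ gives the rest of (3), and the first two bounds in (4) follow. Finally, $y\wedge p$ is constant during flights, and changes by $O(c_ks_k^\beta)=O(\sigma^{2\beta-1})$ at each contact. On the outgoing line it is therefore at most $s_{\min}+CN\sigma^{2\beta-1}\le Cs_{\min}$. Together with (1), this proves the last assertion.
\end{proof}

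\section{Proof of Lemma \ref{pass}}\label{app:pass}

We treat a cusp, and indicate at the end the changes for an ordinary tangency. A ray which hits has collisions $1,\dots,N$, and $\sigma=s_1\to0$ as the entry screen shrinks. Flights $0$ and $N$ join the series to the screens. We put
\[
a_0=a_N:=\sigma^{\beta-1},\qquad\bar w:=\min(1,w_1,w_N).
\]
By Proposition \ref{corner}, $c_k\ge c\bar w\max(a_{k-1},a_k)$ for all $k$. Also $\kappa_k\asymp s_k^{\beta-2}$.

For $j\ge1$, let $G_j$ be the minimum of the function $\phi_\pm$ of the opposite wall along the half-line leaving $q_j$, divided by $h(y_j)$. Define $G_0$ in the same way from the backward half-line at $q_1$. These functions are at most $1$, and are $C^1$ where they lie in $[-1/2,1/2]$. The hitting branches are indexed by the first wall and by $N$, and have weights
\begin{equation}\label{weight}
\vartheta(\sigma/\eta)\,\vartheta(w_1/\eta)\,\vartheta(G_0/\eta)\,\vartheta(w_N/\eta)\,\vartheta(G_N/\eta).
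\end{equation}
These are further split by the partition of unity for the exit screens. For fixed $\eta$, only finitely many weights are nonzero, and each is supported in the domain of its branch.

\subsection{Distortion}
For an arbitrary variation, put
\[
\zeta:=|\delta x|+\sqrt{\cE},\qquad\Delta:=\zeta\,\sigma^{1/2-\beta}.
\]
Then $\zeta\asymp|\delta x|+|\delta x'|$, and $|\delta q|\le C\zeta$ throughout the passage. Each term of \eqref{energy} is at most $\zeta^2$. With Proposition \ref{corner}(2), this gives
\begin{equation}\label{loc}
|\xi_k|\le C\Delta\bar w^{-1/2}s_k,\qquad|\delta\bn_k|\le C\Delta\bar w^{-1/2}s_k^{\beta-1},\qquad|\delta v_k|\le C\Delta a_k .
\end{equation}
Using $c_k=-\langle v_{k-1},\bn_k\rangle$ and \eqref{flight}, we deduce that
\begin{equation}\label{loc2}
|\delta c_k|/c_k+|\delta\tau_k|/\tau_k\le C\Delta\bar w^{-3/2}.
\end{equation}

Adding such errors over $k$ would lose a factor $N$. We avoid this by estimating the second variation of length as a quadratic form. Let $V_0,V_{N+1}$ be tangent to the hyperplanes of the screens and $V_k$ to the wall at $q_k$. With $\Pi_k$ the projection onto $v_k^\perp$, set
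\[
\cH:=\langle BV_0,V_0\rangle+\sum_{k=0}^N\frac{|\Pi_k(V_{k+1}-V_k)|^2}{\tau_k}+\sum_{k=1}^N2c_k\mathrm{II}(V_k,V_k).
\]
Minimizing at fixed $V_{N+1}$ gives the form $B'$, and the minimizer has $V_0=AV_{N+1}$. When the ray varies, we hold fixed $B$, $V_0$, $V_{N+1}$ and the horizontal parts of the other $V_k$. We claim that
\begin{equation}\label{dH}
|\delta\cH|\le C\Delta\bar w^{-3/2}\,\cH .
\end{equation}

For the collision terms this follows from \eqref{cusp}, \eqref{loc} and \eqref{loc2}. Let $\cH_k$ be the sum of flight term $k$ and its adjacent collision terms, and put $U:=V_{k+1}-V_k$. For $1\le k<N$, we have
\begin{gather*}
\tau_k\cH_k\ge|\Pi_kU|^2+c\bar w\,s_k^{2\beta-2}(|V_k|^2+|V_{k+1}|^2),\\
a_k|U|\le2|\Pi_kU|+Cs_k^{\beta-1}(|V_k|+|V_{k+1}|).
\end{gather*}
The second inequality comes from the vertical component of $U=\Pi_kU+\langle U,v_k\rangle v_k$. Hence, by \eqref{loc},
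\[
|\delta(\Pi_kU)|\le C\big(|\delta v_k||U|+|\delta\bn_k||V_k|+|\delta\bn_{k+1}||V_{k+1}|\big)\le C\Delta\bar w^{-1}\sqrt{\tau_k\cH_k}.
\]
For $k=0,N$ the same conclusion holds, since $\tau_k\asymp1$ and $|V_k|+|V_{k+1}|\le C\bar w^{-1/2}\sigma^{3/2-\beta}\sqrt{\cH_k}$. With \eqref{loc2} and $\sum\cH_k\le2\cH$, this proves \eqref{dH}.

Minimization preserves the relative bound \eqref{dH}, so $|\delta B'|\le C\Delta\bar w^{-3/2}$. The variation $\dot V$ of the minimizer $V$ satisfies $\cH(\dot V,\dot V)=-\delta\cH(V,\dot V)$. Moreover $|\dot V_0|^2\le C\cH(\dot V,\dot V)$, because $B^s\ge c$. So $|\delta A|\le C\Delta\bar w^{-3/2}$ as well.

Up to smooth factors from the screens, $J=\prod_{k=0}^N\det(\Id+\tau_k\hat B_k)$, where $\hat B_k$ is the curvature at the start of flight $k$. The form $\langle\hat B_k\Pi_kV_k,\Pi_kV_k\rangle$ is the minimum of $\cH$ truncated at collision $k$, so it satisfies \eqref{dH}. So does the form $|\Pi_kV_k|^2/\tau_k$, because $|\Pi_kV_k|\ge c_k|V_k|$. The eigenvalues of $\tau_k\hat B_k$ therefore have relative variation at most $C\Delta\bar w^{-3/2}$. Since $t/(1+t)\le\log(1+t)$,
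\[
|\delta\log J|\le C\Delta\bar w^{-3/2}\Big(1+\sum_k\log\det(\Id+\tau_k\hat B_k)\Big).
\]

To bound the sum, put $\mathsf b_k:=s_k\|\hat B_k\|$. For $1\le k\le N-2$,
\[
\mathsf b_{k+1}\le\frac{(1+\varrho_k)\mathsf b_k}{1+\varrho_k\mathsf b_k}+C\varrho_k .
\]
As $\varrho_1\asymp1$, we have $\mathsf b_2\le C$. As $\varrho_k\le C$, the recursion preserves a sufficiently large upper bound. So $\tau_k\|\hat B_k\|\le C\varrho_k$ for $1<k<N$, and $\sum\varrho_k\le C\log(1/\sigma)$ by Proposition \ref{corner}(3),(4). For $k=0,1,N$ we use $\|\hat B_k\|\le C/(\sigma\bar w)$. Thus \eqref{tame1} holds with
\begin{equation}\label{Gamma}
\Gamma=C\sigma^{1/2-\beta}\,\bar w^{-3/2}\log\frac2{\sigma\bar w}.
\end{equation}
All these estimates apply equally to the part of a passage up to collision $j$, with $w_j$ in place of $w_N$.

\subsection{Nearly tangent entries and exits}
By \eqref{gradg}, the vertical derivative of $g_\pm$ along a front has constant sign and modulus at least $1/2$. Integrating by parts against $\max(-t,\min(g_\pm,t))$ gives
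\begin{equation}\label{slab}
\nu(|g_\pm|\le t)\le CtZ(\nu).
\end{equation}
Let $\nu_s$ be the restriction of $\nu$ to the hitting rays with $\sigma\asymp s$. Such a ray has $|g_\pm|\le Cw_1^2s^\beta$ for the wall it hits first. If $G_0\le t\le1/2$, it has $|g_\mp|\le Cts^\beta$ for the other wall. Hence $\nu_s$ has mass at most $Cs^\beta Z(\nu)$, and
\begin{equation}\label{entry}
\nu_s(w_1^2\le t\ \text{ or }\ G_0\le t)\le Cts^\beta Z(\nu).
\end{equation}
We next prove that, for all small $t$,
\begin{equation}\label{exit}
\sum_{j\ge1}\nu_s(N\ge j,\ |G_j|\le t)\le Cts^\beta\log(1/s)\,\|\nu\| .
\end{equation}

Suppose $|G_j|\le1/2$. Then $w_j\le C$, since a steeper ray penetrates deeply into the opposite scatterer. So $s_j\asymp s$, and by Proposition \ref{corner}(3) each ray has boundedly many such $j$. If $j\ge2$, we also have $w_j\ge c$. Indeed, the convex function $\phi_\pm$ of the opposite wall has risen from $0$ to $h(y_j)$ during the preceding flight. Its slope on arrival is thus at least $cs^{\beta-1}$, and the reflection must reverse its sign.

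It follows that the curvature just before collision $j$ is $O(1/s)$, and that $\|\hat B_j\|\le C\kappa_j/c_j$. The minimum defining $G_j$ is attained at a time $t_*\asymp s$. There $\nabla\phi_\pm=-\bn_j+O(s^{\beta-1})$ is orthogonal to $v_j$.

Let $\Xi$ be the vector field on $W$ which displaces $q_j$ by $\xi_j=s(v_j-c_j\bn_j)$. Just after the collision, $\delta q=-sc_j\Pi_j\bn_j$. Since $\langle\hat B_j\Pi_j\bn_j,\Pi_j\bn_j\rangle\asymp\kappa_j/c_j$, the numerator of $G_j$ has derivative
\[
\langle\nabla\phi_\pm,(\Id+t_*\hat B_j)\delta q\rangle\asymp s^\beta .
\]
Also $|\Xi\log h(y_j)|\le C$. So $\Xi G_j\asymp1$ on $\{|G_j|\le t_0\}$, for some constant $t_0>0$.

The front is convex, so $|\Xi|\le C|\delta q|\le Cs^\beta$ on the entry screen. The energy up to collision $j$ is at most $\langle\hat B_j\delta q,\delta q\rangle\le Cs^{2\beta-1}$. Thus $\Delta\le C$ for this variation.

We have $\xi_j=\frac s2(v_{j-1}+v_j)$, so its divergence on the wall is at most $Cs(1/s+c_j\kappa_j)\le C$. Up to a smooth factor, the area element of the wall is $c_j^{-1}\prod_{k<j}\det(\Id+\tau_k\hat B_k)\,du$. The distortion estimates and \eqref{dB} now give
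\[
|\dv\Xi|\le Cw_1^{-3/2}\log\frac C{sw_1}+Cs^\beta|\nabla B| .
\]

Let $\psi$ be the product of $\vartheta(w_1/\eta)\vartheta(G_0/\eta)$ and a smooth bump in $\sigma/s$. By \eqref{loc} and \eqref{loc2}, and since $|\Xi g_\pm|\le Cs^\beta$,
\[
|\Xi\psi|\le C\big(w_1^{-3/2}+\eta^{-1}\bI_{\{G_0\le2\eta\}}\big).
\]
Choose $k_t\in C_c^1(-t_0,t_0)$ with $|k_t|\le Ct$, $k_t'=1$ on $[-t,t]$, and $k_t'\ge-Ct$ everywhere. The function $\rho\psi k_t(G_j)$ has compact support in the set where the first $j$ collisions are transversal. Therefore
\[
\int\rho\psi\,k_t'(G_j)\,\Xi G_j\,du=-\int k_t(G_j)\dv(\rho\psi\Xi)\,du,
\]
and so
\[
\int_{|G_j|\le t}\psi\,d\nu\le Ct\int_{|G_j|\le t_0}\big(\rho\psi+|\dv(\rho\psi\Xi)|\big)\,du .
\]
Sum over $j$, using the bounded multiplicity, and estimate the right side by \eqref{entry}. Letting $\eta\to0$ proves \eqref{exit}.

If $N\ge2$ and $w_N^2\le t$ is small, then $|G_{N-1}|\le Ct$. Combining \eqref{entry} and \eqref{exit}, we obtain, for $t\le1$,
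\begin{equation}\label{both}
\nu_s\big(\min(\bar w^2,G_0,G_N)\le t\big)\le Cts^\beta\log(1/s)\,\|\nu\| .
\end{equation}
In particular, the mass lost by the cutoffs tends to zero with $\eta$.

\subsection{End of the proof}
At the first and last collisions, on the side of the screens,
\[
|\langle\bn_k,\delta q\rangle|\le c_k|\xi_k|\le C\zeta\sqrt{c_k/\kappa_k}\le C\sigma^{1/2}\zeta .
\]
The minima defining $g_\pm$, and those defining $G_0$ and $G_N$ when these are small, are attained within distance $C\sigma$ of these collisions. There $\nabla\phi_\pm=\pm\bn_k+O(\sigma^{\beta-1})$ for a suitable sign. Also $|\delta v_0|+|\delta v_N|\le C\zeta$. So $g_\pm$ and the numerators of $G_0,G_N$ vary by $O(\sigma^{1/2}\zeta)$. Along a front $\zeta\le C|\delta u'|$, which proves (b).

Differentiating \eqref{weight}, we see that we may take
\[
\Lambda=C\sigma^{1/2-\beta}\big(\bar w^{-3/2}+\eta^{-1}\bI_{\{\min(G_0,G_N)\le2\eta\}}\big).
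\]
By \eqref{Gamma} and \eqref{both}, for $\eps_0$ small,
\[
\int(\Gamma^{1+\eps_0}+\Lambda)\,d\nu_s\le Cs^{1/4}\|\nu\| .
\]
Summing over dyadic $s=o(1)$ proves \eqref{tame2} for the hitting branches, and also (a). On the missing branch, $\Gamma$ is bounded and \eqref{tame2} follows from \eqref{slab}.

For (c), the outgoing line passes within $o(1)$ of $P$ with slope $o(1)$. If it avoids the given neighbourhood, its horizontal velocity has changed by at least some fixed $\delta>0$. This change is at most $C\sigma\sum c_k\kappa_k$. Along a convex front $|\xi_k|\ge c|\delta u|$, so
\[
\frac{c\,\delta}{\sigma}\,|\delta u|^2\le\cE\le C|\delta u'|^2 .
\]
Hence $|A|^2\le C\sigma/\delta=o(1)$.

At an ordinary tangency $N=1$, and the hitting weight is $\vartheta(c_1/\eta)$. The distortion argument applies with $\sigma=s_1=1$ and $\bar w=c_1$. It gives $\Gamma+\Lambda\le Cc_1^{-3/2}\log(2/c_1)$. By \eqref{slab}, $\nu(c_1\le t)\le Ct^2Z(\nu)$, and $c_1=o(1)$. This gives tameness and (a). The bound $|\delta g|\le Cc_1^{1/2}\zeta$ gives (b), and (c) is vacuous.\qed

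\begin{thebibliography}{JMPVZ21}
\bibitem[AFP00]{AFP00} L. Ambrosio, N. Fusco and D. Pallara. \emph{Functions of Bounded Variation and Free Discontinuity Problems}. Oxford University Press, 2000.
\bibitem[BBT08]{BBT08} P. Bachurin, P. B\'alint and I. P. T\'oth. Local ergodicity for systems with growth properties including multi-dimensional dispersing billiards. \emph{Israel J. Math.} 167, 2008.
\bibitem[BCD11]{BCD11} P. B\'alint, N. Chernov and D. Dolgopyat. Limit theorems for dispersing billiards with cusps. \emph{Comm. Math. Phys.} 308, 2011.
\bibitem[BCST02]{BCST02} P. B\'alint, N. Chernov, D. Sz\'asz and I. P. T\'oth. Multi-dimensional semi-dispersing billiards: singularities and the fundamental theorem. \emph{Ann. Henri Poincar\'e} 3, 2002.
\bibitem[BCST03]{BCST03} P. B\'alint, N. Chernov, D. Sz\'asz and I. P. T\'oth. Geometry of multi-dimensional dispersing billiards. \emph{Ast\'erisque} 286, 2003.
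\bibitem[BT08]{BT08} P. B\'alint and I. P. T\'oth. Exponential decay of correlations in multi-dimensional dispersing billiards. \emph{Ann. Henri Poincar\'e} 9, 2008.
\bibitem[Ber79]{Ber79} H. Berbee. \emph{Random Walks with Stationary Increments and Renewal Theory}. Mathematisch Centrum, Amsterdam, 1979.
\bibitem[CCL26]{CCL26} G. Canestrari, S. Chen and C. Liverani. Sinai billiards and the Lorentz gas in dimension three. arXiv:2612.34990, 2026.
\bibitem[CD09]{CD09} N. Chernov and D. Dolgopyat. Brownian Brownian motion I. \emph{Mem. Amer. Math. Soc.} 198, 2009.
\bibitem[CM07]{CM07} N. Chernov and R. Markarian. Dispersing billiards with cusps: slow decay of correlations. \emph{Comm. Math. Phys.} 270, 2007.
\bibitem[HZ00]{HZ00} M. Henk and C. Zong. Segments in ball packings. \emph{Mathematika} 47, 2000.
\bibitem[JMPVZ21]{JMPVZ21} P. Jung, I. Melbourne, F. P\`ene, P. Varandas and H.-K. Zhang. Necessary and sufficient condition for $M_2$-convergence to a L\'evy process for billiards with cusps at flat points. \emph{Stoch. Dyn.} 21, 2021.
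\bibitem[JPZ20]{JPZ20} P. Jung, F. P\`ene and H.-K. Zhang. Convergence to $\alpha$-stable L\'evy motion for chaotic billiards with several cusps at flat points. \emph{Nonlinearity} 33, 2020. arXiv:1809.08021.
\bibitem[JZ18]{JZ18} P. Jung and H.-K. Zhang. Stable laws for chaotic billiards with cusps at flat points. \emph{Ann. Henri Poincar\'e} 19, 2018.
\bibitem[Kal02]{Kal02} O. Kallenberg. \emph{Foundations of Modern Probability}, 2nd edition. Springer, 2002.
\bibitem[LPZ26]{LPZ26} M. Lenci, F. P\`ene and H.-K. Zhang. Limit theorems for dispersing billiards with infinite cusps. arXiv:2611.13786, 2026.
\bibitem[LW95]{LW95} C. Liverani and M. Wojtkowski. Ergodicity in Hamiltonian systems. \emph{Dynamics Reported} 4, 1995.
\bibitem[Mac83]{Mac83} J. Machta. Power law decay of correlations in a billiard problem. \emph{J. Stat. Phys.} 32, 1983.
\bibitem[MV20]{MV20} I. Melbourne and P. Varandas. Convergence to a L\'evy process in the Skorohod $M_1$ and $M_2$ topologies for nonuniformly hyperbolic systems, including billiards with cusps. \emph{Comm. Math. Phys.} 375, 2020.
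\bibitem[MZ15]{MZ15} I. Melbourne and R. Zweim\"uller. Weak convergence to stable L\'evy processes for nonuniformly hyperbolic dynamical systems. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 51, 2015.
\bibitem[NT26]{NT26} P. N\'andori and I. P. T\'oth. Explicit examples of dispersing billiards on the torus with finite horizon and no corner points. arXiv:2612.15017, 2026.
\bibitem[Rue97]{Rue97} D. Ruelle. Differentiation of SRB states. \emph{Comm. Math. Phys.} 187, 1997.
\bibitem[Sz\'a17]{Sza17} D. Sz\'asz. Multidimensional hyperbolic billiards. arXiv:1701.02955, 2017.
\bibitem[Zha17]{Zha17} H.-K. Zhang. Decay of correlations for billiards with flat points II: cusps effect. \emph{Contemp. Math.}, 2017.
\bibitem[Zwe07]{Zwe07} R. Zweim\"uller. Mixing limit theorems for ergodic transformations. \emph{J. Theoret. Probab.} 20, 2007.
\end{thebibliography}
\end{document}
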